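\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.01in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ycal}{\mathcal{Y}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\MacP}{MacP}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
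\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Splitting theorem for matroid Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real vector bundle can be recovered, up to stable isomorphism, from its matroid bundle. It follows that every characteristic class, in every cohomology theory, extends to matroid bundles, as conjectured by MacPherson. In particular, matroid bundles have integral Pontryagin classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Gr(k,n)$ be the Grassmannian of $k$-planes in $\R^n$, where $k\geq1$. The sign patterns of the vectors in $V\in\Gr(k,n)$ form an oriented matroid $\mu(V)$. As a finite substitute for $\Gr(k,n)$, MacPherson~\cite{Mac93} introduced the poset $\MacP(k,n)$ of all rank $k$ oriented matroids on $\{1,\dots,n\}$, realizable or not. The assignment $\mu$ induces a continuous map
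\[\tilde\mu:\Gr(k,n)\to\|\MacP(k,n)\|\]
to the order complex of this poset. For $n=\infty$, the source $BO(k)$ classifies vector bundles and the target classifies \emph{matroid bundles}. MacPherson conjectured that no characteristic class is lost in passing from a vector bundle to its matroid bundle; see~\cite[Introduction]{AD02}. Our main result settles this conjecture.

\begin{theorem}\label{thm:main}
For every $k$ and every generalized cohomology theory $h$, the map
\[\tilde\mu^*:h^*(\|\MacP(k,\infty)\|)\to h^*(BO(k))\]
is a split surjection. In particular, the integral Pontryagin classes extend to matroid bundles.
\end{theorem}

The essential case is real $K$-theory, where we extend the tautological bundle $\gamma$ itself.

\begin{theorem}\label{thm:KO}
For all $k\leq n\leq\infty$, there is a class $\kappa\in KO(\|\MacP(k,n)\|)$ such that $\tilde\mu^*\kappa=[\gamma]$. Thus the standard map $\Gr(k,n)\to BO$ factors through $\tilde\mu$ up to homotopy.
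\end{theorem}

\begin{corollary}\label{cor:bundles}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $B$ be a finite simplicial complex. Two rank $k$ vector bundles over $B$ with isomorphic matroid bundles are stably isomorphic. If $\dim B<k$, then the map from isomorphism classes of rank $k$ vector bundles to isomorphism classes of rank $k$ matroid bundles has a natural left inverse.
\item The map $\pi_i(\Gr(k,n))\to\pi_i(\|\MacP(k,n)\|)$ is split injective for $1\leq i<\min(k,n-k)$.
\end{enumerate}
\end{corollary}

\subsection{History and motivation}
Oriented matroids entered differential topology with the formula of Gelfand and MacPherson~\cite{GM92} for the rational Pontryagin classes of a triangulated manifold. That formula integrates over a combinatorial version of the bundle of $2$-plane Grassmannians. It requires an additional input, called a \emph{fixing cycle}, which they obtain from a smooth structure. MacPherson~\cite{Mac93} then defined matroid bundles and combinatorial differential manifolds, with the aim of encoding smooth topology by finite data. See~\cite{And99} for a survey.

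The map $\tilde\mu$ is a homotopy equivalence for $k=1$, and for $k=2$ by work of Babson~\cite{Bab93}. Anderson~\cite{And98} studied its effect on $\pi_i$ for $i\leq2$. The closest predecessor of our work is the paper of Anderson and Davis~\cite{AD02}, who attached a spherical quasifibration to every matroid bundle. This gave them Stiefel--Whitney and Euler classes, and hence Theorem~\ref{thm:main} for $h=H^*(-;\Z/2)$. It also showed that, in the stable range, $\pi_{4m}(\|\MacP(k,n)\|)$ has a certain finite cyclic subquotient coming from the $J$-homomorphism. Corollary~\ref{cor:bundles}(ii) gives an infinite cyclic direct summand.

Biss~\cite{Bis03} published the claim that $\tilde\mu$ is always a homotopy equivalence, which would have implied all the results above. Mn\"ev~\cite{Mne07} pointed out an error, and the claim was withdrawn. We use nothing from~\cite{Bis03}, and we do not assert that $\tilde\mu$ is a homotopy equivalence.

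Rational Pontryagin classes depend only on the underlying PL bundle, so they can also be approached through the PL topology of oriented matroids; cf.~\cite{And99,And01}. We claim no priority for rational coefficients. The integral statements are of a different nature. Milnor~\cite[Section~9]{Mil64} found a vector bundle with a nonzero integral Pontryagin class which is stably trivial as a topological $\R^k$-bundle. Therefore Theorems~\ref{thm:main} and~\ref{thm:KO} cannot be obtained from the spherical fibration, or from a PL or topological bundle, underlying a vector bundle. They show that matroid bundles retain information that belongs to the smooth category.

\subsection{Planes, cones, and links}\label{sec:intro_links}
Given an oriented matroid $M$ on a finite set $E$, let $C(M)\subset\R^E$ be the union of the closed orthants indexed by the covectors of $M$. We study the space
\[\Gr_2(M):=\{P\subset\R^E\mid P\text{ is a $2$-dimensional subspace contained in }C(M)\}.\]
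These spaces grow as $M$ moves up in $\MacP(k,n)$. We show that each of them is homotopy equivalent to $\Gr(2,k)$, compatibly with the inclusions. Hence they form a fibration, up to homotopy, over $\|\MacP(k,n)\|$. For even $k$, the class $\kappa$ is the transfer of the tautological $2$-plane bundle along this fibration.

To determine the topology of $\Gr_2(M)$, we adapt the method that Galashin, Karp, and Lam~\cite{GKL22}, building on Fomin and Shapiro~\cite{FS00}, used to prove that totally nonnegative flag varieties are regular CW complexes. They use charts with a dilation action to write their space locally as the product of a cell and the cone over a link. They then determine the links by induction, using the fact that a link inside a link is again a member of the same family.

In our setting, we fix $e\in E$ and consider the planes on which the coordinate $x_e$ is not identically zero. This open subset of $\Gr_2(M)$ carries a dilation action, and it is a union of pieces
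\begin{equation}\label{eq:intro_product}
\Ocal_Y\cong\Pi_Y\times\Cone(\Lk_Y),
\end{equation}
where $\Pi_Y$ is an open simplex, $\Lk_Y$ is a finite simplicial complex, and $\Cone$ denotes the open cone. We place the complexes $\Lk_Y$ in a larger family, to which link induction applies. The outcome is that they are contractible unless $e$ is a coloop, so that deleting $e$ does not change the homotopy type of $\Gr_2(M)$.

\begin{example}\label{ex:intro}
Let $M=\mu(V)$ for the plane $V=\{x_1-x_2+x_3=0\}$ in $\R^3$. Then $C(M)$ is the complement of the open orthants $(+,-,+)$ and $(-,+,-)$. The space $\Gr_2(M)$ consists of the planes $\{ax_1-bx_2+cx_3=0\}$ with $a,b,c\geq0$ and $a+b+c=1$, so it is the triangle $\Gr_{\geq0}(2,3)$. Take $e=3$. The plane $\{x_3=0\}$ is a vertex, and the $\Pi_Y$ are the three cells of the opposite edge. Each $\Lk_Y$ is a point, and the dilation moves along the segments joining that edge to the vertex.
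\end{example}

\begin{remark}
Link induction is used in~\cite{GKL22} to find homeomorphism types, which requires the Poincar\'e conjecture. We need only homotopy types, and that step is replaced here by Smale's mapping theorem. The base of our induction is a theorem of Edelman and Walker~\cite{EW85}.
\end{remark}

\begin{remark}
The idea of working with $2$-planes comes from~\cite{GM92}. Babson~\cite{Bab93} determined the homotopy type of the poset of rank $2$ strong map images of a fixed $M$. That poset is not monotone in $M$, which is why we use $\Gr_2(M)$. The set $C(M)$ is the cone over a complex of acyclic sets in the sense of Edelman~\cite{Ede84}. The idea of recovering a bundle from a bundle of rank $2$ by a transfer is due to Becker~\cite{Bec74}, following Segal~\cite{Seg73}.
\end{remark}

\subsection{Outline}
Section~\ref{sec:overview} introduces systems of cones and states the two results from which Theorem~\ref{thm:KO} follows. The first is proved in Section~\ref{sec:top}. The second is proved in Section~\ref{sec:links}, after some background on oriented matroids in Section~\ref{sec:OM}. We deduce the results of the introduction in Section~\ref{sec:proof}. Section~\ref{sec:TNN} relates our spaces to total positivity, and Section~\ref{sec:further} lists some open problems.

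\section{Overview of the proof}\label{sec:overview}
The construction of $\kappa$ uses only three properties of the sets $C(M)$, which we isolate first.

\subsection{Systems of cones}
For a closed semialgebraic set $C\subset\R^n$, let $\Gr_j(C)$ be the set of $j$-dimensional linear subspaces contained in $C$. It is a compact semialgebraic subset of $\Gr(j,n)$. We write $KO(X):=[X,\Z\times BO]$.

\begin{definition}\label{dfn:system}
Let $Q$ be a finite poset. A \emph{system of cones of rank $k$} over $Q$ is a family $(C_a)_{a\in Q}$ of closed semialgebraic cones in $\R^n$ with the following properties.
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item\label{C1} If $a\leq a'$, then $C_a\subset C_{a'}$.
\item\label{C2} The set $\Gr_k(C_a)$ is nonempty for all $a\in Q$.
\item\label{C3} For all $a\in Q$ and $V\in\Gr_k(C_a)$, the inclusion $\Gr_2(V)\hookrightarrow\Gr_2(C_a)$ is a homotopy equivalence.
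\end{enumerate}
\end{definition}

Each point $b\in\|Q\|$ lies in the interior of a unique simplex $a_0<\dots<a_m$, called its \emph{carrier}. We set $C_b:=C_{a_0}$, and define
\begin{equation}\label{eq:EY}
\Ecal:=\{(b,P)\mid b\in\|Q\|,\ P\in\Gr_2(C_b)\},\qquad
\Ycal:=\{(b,V)\mid b\in\|Q\|,\ V\in\Gr_k(C_b)\}.
\end{equation}
By~\ref{C1}, $\Ecal$ is the union over all chains of the products $[a_0,\dots,a_m]\times\Gr_2(C_{a_0})$, where $[a_0,\dots,a_m]$ is the closed simplex. The same holds for $\Ycal$ with $\Gr_k$ in place of $\Gr_2$. Thus both spaces are compact and semialgebraic. Let $p:\Ycal\to\|Q\|$ and $q:\Ycal\to\Gr(k,n)$ be the projections.

\begin{theorem}\label{thm:system}
Let $k\geq2$ be even. Every system of cones of rank $k$ over $Q$ determines a class $\kappa\in KO(\|Q\|)$ satisfying $p^*\kappa=q^*[\gamma]$. This class is compatible with restriction to subposets of $Q$, and it is unchanged when $\R^n$ is included in $\R^{n+1}$.
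\end{theorem}

\begin{theorem}\label{thm:OM_system}
For all $k\leq n<\infty$, the sets $C(M)$ form a system of cones of rank $k$ over $\MacP(k,n)$.
\end{theorem}

\subsection{Plan of the proof}
The axioms imply that $\Ecal\to\|Q\|$ is a quasifibration, and that its pullback along $p$ is equivalent to the Grassmann bundle $\Gr_2(q^*\gamma)$. Theorem~\ref{thm:system} then follows from the naturality of the transfer and an identity for ordinary vector bundles (Lemma~\ref{lemma:transfer}).

The substance of Theorem~\ref{thm:OM_system} is~\ref{C3}. We degenerate $V$ to a coordinate subspace $\R^B$, and delete the elements outside $B$ one at a time. Each deletion is handled by the product structure~\eqref{eq:intro_product} and link induction.

Finally, we show that for $Q=\MacP(k,n)$ the map $q$ is a homotopy equivalence and $p\simeq\tilde\mu\circ q$. This gives Theorem~\ref{thm:KO}.

\section{Topological results}\label{sec:top}

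\subsection{Topological background}
Compact semialgebraic sets are triangulable, so we may treat them as finite complexes. In particular, they are locally contractible, and the following is a special case of Smale's mapping theorem.

\begin{theorem}[\cite{Sma57}]\label{thm:Smale}
A continuous semialgebraic map between compact semialgebraic sets is a homotopy equivalence if all of its fibers are nonempty and contractible.
\end{theorem}

A map is a \emph{quasifibration} if the inclusion of each fiber into the corresponding homotopy fiber is a weak equivalence.

\begin{theorem}[{\cite[Section~1, lemma in the proof of Theorem~B]{Qui73}}]\label{thm:Quillen}
Consider a diagram of spaces indexed by a poset $Q$, all of whose maps are homotopy equivalences. Then the projection from its homotopy colimit to $\|Q\|$ is a quasifibration.
\end{theorem}

We next recall the Becker--Gottlieb transfer; see~\cite{BG75,BG76}, and see~\cite[Sections~15.3 and~15.4]{MS06} for the agreement of its two constructions. Let $\pi:X\to B$ be a Hurewicz fibration over a finite complex, with fibers homotopy equivalent to finite complexes. The transfer is a stable map $B_+\to X_+$, so it induces a homomorphism
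\[\tau_\pi:KO(X)\to KO(B).\]
It is natural in the following sense. Suppose that $\pi':X'\to B'$ is another such fibration, and that $\tilde f:X'\to X$ covers $f:B'\to B$ and is a homotopy equivalence on each fiber. Then
\begin{equation}\label{eq:natural}
f^*\circ\tau_\pi=\tau_{\pi'}\circ\tilde f^*.
\end{equation}

Now let $H$ be a compact Lie group, and let $F$ be a closed smooth $H$-manifold, equivariantly embedded in an orthogonal representation $W$ with normal bundle $\nu$. Denote Thom spaces by superscripts. The Pontryagin--Thom collapse gives an $H$-map
\begin{equation}\label{eq:collapse}
t:S^W\to F^{\nu}\hookrightarrow F^{\nu\oplus TF}=F_+\wedge S^W.
\end{equation}
Its composition with the projection to $S^W$ has degree $\chi(F)$~\cite[Theorem~2.4]{BG75}. Suppose that $X=\mathcal P\times_HF$ for a principal $H$-bundle $\mathcal P\to B$, and let $\omega:=\mathcal P\times_HW$. Applying $t$ in each fiber gives a map $t_{\mathcal P}:B^\omega\to X^{\pi^*\omega}$, and the transfer is obtained from it by adding a complementary bundle $\omega'$ of $\omega$. Consequently, if $U$ is a $KO$-theory Thom class of $\omega$, then
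\begin{equation}\label{eq:Thom}
t_{\mathcal P}^*(x\cdot\pi^*U)=\tau_\pi(x)\cdot U\qquad\text{for all $x\in KO(X)$}.
\end{equation}
(To see this, multiply both sides by the Thom class $U'$ of $\omega'$ for which $UU'$ is the suspension class.)

\subsection{Grassmann bundles}
The following identity is in the spirit of~\cite{Bec74}, and~\eqref{eq:character} below is a form of the character formula for induction in~\cite{Seg68}. We include a proof.

\begin{lemma}\label{lemma:transfer}
Let $\xi$ be a real vector bundle of even rank $k\geq2$ over a finite complex $B$. Let $\pi:\Gr_2(\xi)\to B$ be the bundle of $2$-planes in $\xi$, and let $\eta$ be the tautological rank $2$ bundle on $\Gr_2(\xi)$. Then $\tau_\pi[\eta]=[\xi]$ in $KO(B)$.
\end{lemma}

\begin{proof}
Let $H:=O(k)$ and $F:=\Gr(2,k)$, and let $\mathcal P$ be the orthonormal frame bundle of $\xi$. We also write $\eta$ for the $H$-equivariant tautological bundle on $F$. Sending a plane to its orthogonal projector embeds $F$ in the representation $W_0$ of symmetric matrices, and hence in $W:=W_0\otimes_\R\mathbb H^2$. The dimension of $W$ is divisible by $8$. The group $H$ acts on $W$ through a compact symplectic group, which is simply connected, so $W$ is a spin representation. It is also a complex representation.

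By equivariant Bott periodicity~\cite[Sections~4 and~6]{Ati68}, $\widetilde{KO}_H(S^W)$ is a free $RO(H)$-module generated by the Bott class $\beta$. The complexification of $\beta$ equals the complex Bott class of $W$ up to a unit of $R(H)$. Define $\theta\in RO(H)$ by
\begin{equation}\label{eq:theta}
t^*([\eta]\cdot\beta)=\theta\cdot\beta.
\end{equation}
Passing to bundles associated with $\mathcal P$ turns $\beta$ into a Thom class of $\omega$. Hence~\eqref{eq:Thom} gives $\tau_\pi[\eta]=[\mathcal P\times_H\theta]$. It remains to show that $\theta$ has the same character as the standard representation $\R^k$.

Fix $g\in H$. Given an equivariant bundle on an $H$-space $Z$, complexify it, restrict it to the fixed set $Z^g$, and split it into $g$-eigenbundles $\zeta_\lambda$. The class $\ch_g:=\sum_\lambda\lambda\ch(\zeta_\lambda)\in H^*(Z^g;\C)$ is additive, multiplicative, and natural in $Z$. For the complex Bott class of $W$, it equals $\det_\C(1-g\mid W/W^g)$ times a generator of $\widetilde H^*(S^{W^g};\C)$. Therefore $\ch_g(\beta)\neq0$.

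The restriction of $t$ to $g$-fixed sets is the map~\eqref{eq:collapse} for the embedding $F^g\subset W^g$. Apply $\ch_g$ to~\eqref{eq:theta}. Since $\widetilde H^*(S^{W^g};\C)$ is concentrated in a single degree, only the degree $0$ part of $\ch_g(\eta)$ contributes. On a connected component $K$ of $F^g$, this part is the trace of $g$ on any plane $P_K\in K$. Using the degree formula after~\eqref{eq:collapse} for each $K$, and cancelling $\ch_g(\beta)$, we obtain
\begin{equation}\label{eq:character}
\theta(g)=\sum_{K}\chi(K)\tr(g\mid P_K).
\end{equation}

Write $\R^k=V_+\oplus V_-\oplus\bigoplus_{0<\alpha<\pi}V_\alpha$, where $g$ acts by $\pm1$ on $V_\pm$ and by $e^{i\alpha}$ on $V_\alpha\cong\C^{m_\alpha}$. Let $d_\pm:=\dim V_\pm$. The components of $F^g$ are the nonempty spaces in the following list:
\begin{itemize}
\item the space of complex lines in $V_\alpha$, with Euler characteristic $m_\alpha$ and trace $2\cos\alpha$;
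\item the space $\Gr_2(V_\pm)$, with Euler characteristic $\lfloor d_\pm/2\rfloor$ and trace $\pm2$;
\item the space $\Gr_1(V_+)\times\Gr_1(V_-)$, with trace $0$.
\end{itemize}
Since $k$ is even, $d_+$ and $d_-$ have the same parity. Thus
\[\theta(g)=2\lfloor d_+/2\rfloor-2\lfloor d_-/2\rfloor+\sum_\alpha2m_\alpha\cos\alpha=d_+-d_-+\sum_\alpha2m_\alpha\cos\alpha=\tr(g\mid\R^k).\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:system}}
Let $a\leq a'$. By~\ref{C2} we may choose $V\in\Gr_k(C_a)$, and by~\ref{C1} we have $\Gr_2(V)\subset\Gr_2(C_a)\subset\Gr_2(C_{a'})$. By~\ref{C3}, the first inclusion and the composite are homotopy equivalences. Hence so is the second inclusion.

The homotopy colimit of the diagram $a\mapsto\Gr_2(C_a)$ is glued from the compact spaces $[a_0,\dots,a_m]\times\Gr_2(C_{a_0})$. Its natural map to $\Ecal$ is a continuous bijection, and therefore a homeomorphism. By Theorem~\ref{thm:Quillen}, $\Ecal\to\|Q\|$ is a quasifibration.

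Let $\pi:\widehat\Ecal\to\|Q\|$ be the associated mapping path fibration. Its fibers have the homotopy type of CW complexes, being homotopy fibers of a map between finite complexes. Thus the inclusion of $\Gr_2(C_b)$ in $\pi^{-1}(b)$ is a homotopy equivalence for every $b$, and the transfer $\tau_\pi$ is defined. Let $\widehat\eta$ be the pullback of the tautological bundle along $\widehat\Ecal\to\Ecal\to\Gr(2,n)$, and set
\begin{equation}\label{eq:kappa}
\kappa:=\tau_\pi[\widehat\eta]\in KO(\|Q\|).
\end{equation}
Including $\R^n$ in $\R^{n+1}$ changes neither $\Ecal$ nor $\widehat\eta$. Compatibility with subposets follows from~\eqref{eq:natural}.

The total space of $\pi':\Gr_2(q^*\gamma)\to\Ycal$ consists of the triples $(b,V,P)$ with $P\subset V\subset C_b$. Define
\[\tilde p:\Gr_2(q^*\gamma)\to\Ecal\subset\widehat\Ecal,\qquad(b,V,P)\mapsto(b,P).\]
This map covers $p$, it pulls $\widehat\eta$ back to $\eta$, and by~\ref{C3} it is a homotopy equivalence on each fiber. By~\eqref{eq:natural} and Lemma~\ref{lemma:transfer}, we get $p^*\kappa=\tau_{\pi'}[\eta]=[q^*\gamma]$.\qed

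\section{Oriented matroids: preliminaries}\label{sec:OM}
Our reference for oriented matroids is~\cite{BLSWZ}. Loops and parallel elements are allowed.

\subsection{Covectors and weak maps}
A \emph{sign vector} on $E$ is an element of $\{0,+,-\}^E$. Sign vectors are ordered componentwise, with $0<+$ and $0<-$. For sign vectors with disjoint supports, $X+Y$ denotes the sign vector which agrees with $X$ on $\supp X$, agrees with $Y$ on $\supp Y$, and vanishes elsewhere. We write $\delta_e$ both for the $e$th unit vector of $\R^E$ and for its sign vector. Vectors and sign vectors on a subset of $E$ are extended by zero.

An oriented matroid $M$ on $E$ is given by its set of \emph{covectors}. This set contains $0$ and is closed under negation and under \emph{composition}, where $(X\circ Y)_e$ equals $X_e$ if $X_e\neq0$ and $Y_e$ otherwise. It also satisfies the elimination axiom, of which we need the following case: if $u_f=0$, then
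\begin{equation}\label{eq:elim}
u+\delta_f\text{ and }u-\delta_f\text{ are covectors}\quad\Longrightarrow\quad u\text{ is a covector}.
\end{equation}
The covectors of the \emph{deletion} $M\setminus e$ are the restrictions to $E\setminus\{e\}$ of the covectors of $M$. An element $e$ is a \emph{coloop} if $\delta_e$ is a covector, or equivalently, if $e$ belongs to every basis. For a subspace $V\subset\R^E$, the covectors of $\mu(V)$ are the sign vectors $\sgn(v)$ for $v\in V$.

We call a sign vector $u$ \emph{acyclic} in $M$ if $u\leq X$ for some covector $X$, and we set
\[C(M):=\{x\in\R^E\mid\sgn(x)\text{ is acyclic in }M\},\qquad\Gr_j(M):=\Gr_j(C(M)).\]
The poset $\MacP(k,n)$ is ordered by \emph{weak maps}: $M'\leq M$ if every covector of $M'$ is acyclic in $M$. Adjoining a loop embeds $\MacP(k,n)$ in $\MacP(k,n+1)$, and $\MacP(k,\infty)$ is the union.

\begin{lemma}\label{lemma:C}
Let $M$ be an oriented matroid on $E$.
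\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $C(M)$ is closed and semialgebraic. It is mapped into itself by real scalars and by diagonal matrices with nonnegative entries.
\item We have $M'\leq M$ if and only if $C(M')\subset C(M)$, and $\mu(V)\leq M$ if and only if $V\subset C(M)$.
\item We have $C(M\setminus e)=C(M)\cap\{x_e=0\}$.
\item A subset $B\subset E$ is independent if and only if $\R^B\subset C(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i)--(iii) are immediate from the definitions. If $B$ is independent, then every sign vector on $B$ is the restriction of a covector. If $B$ is dependent, then it supports a signed circuit, and a signed circuit is not acyclic since it is orthogonal to every covector. This proves~(iv).
\end{proof}

\subsection{Tope posets}
Suppose that $M$ has no loops. A \emph{tope} is a covector with support $E$. Given a tope $T_0$, the \emph{tope poset} based at $T_0$ orders the topes $T$ by inclusion of the sets $\{f\mid T_f\neq(T_0)_f\}$. A closed interval in this poset is \emph{facial} if it equals the set of all topes $T\geq X$ for some covector $X$.

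\begin{theorem}[{\cite{EW85}; see~\cite[Theorem~4.4.2]{BLSWZ}}]\label{thm:EW}
Let $T$ lie strictly below $T'$ in a tope poset. If $[T,T']$ is not facial, then the order complex of the open interval $(T,T')$ is contractible.
\end{theorem}

\noindent Removing parallel elements changes neither the tope poset nor its facial intervals, so it does not matter whether $M$ is assumed to be simple. Contractible spaces are always nonempty.

\subsection{The map $\tilde\mu$}
We recall the construction in~\cite[Section~2.2]{AD02}. For $n<\infty$, choose a semialgebraic triangulation of $\Gr(k,n)$ such that $\mu$ is constant on each open simplex $\sigma$. If $\sigma$ is a face of $\sigma'$, then $\mu(\sigma)\leq\mu(\sigma')$. The map $\tilde\mu$ sends the barycenter of $\sigma$ to the vertex $\mu(\sigma)$ and is simplicial on the barycentric subdivision. Therefore
\begin{equation}\label{eq:carrier}
M\leq\mu(V)\quad\text{for every vertex $M$ of the carrier of $\tilde\mu(V)$}.
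\end{equation}
The homotopy class of $\tilde\mu$ is independent of the triangulation, and the map for $n=\infty$ restricts to these maps for all finite $n$.

Isomorphism classes of rank $k$ matroid bundles over a simplicial complex $B$ correspond to homotopy classes of maps $B\to\|\MacP(k,\infty)\|$. The matroid bundle of a vector bundle is obtained by composing its classifying map with $\tilde\mu$; see~\cite[Sections~2.1 and~2.2]{AD02}.

\section{The space of planes of an oriented matroid}\label{sec:links}
In this section, $M$ is an arbitrary oriented matroid on $E$.

\subsection{Links}
Let $Y$ be a nonzero sign vector with support $S$. For $A\subset S$, let $Y^A$ be the sign vector equal to $Y$ on $A$, to $-Y$ on $S\setminus A$, and to $0$ elsewhere. Thus $Y^S=Y$ and $Y^\emptyset=-Y$.

\begin{definition}\label{dfn:link}
Let $u$ be a sign vector vanishing on $S$. The pair $(Y,u)$ is \emph{admissible} if both $u+Y$ and $u-Y$ are acyclic in $M$. In that case, set $R:=E\setminus(S\cup\supp u)$, and define a simplicial complex $\Lk(M,Y,u)$ as follows. Its faces are the pairs $(w,\mathcal A)$, where $w$ is a sign vector on $R$ and $\mathcal A$ is a chain of nonempty proper subsets of $S$, such that
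\begin{equation}\label{eq:face}
u+w+Y^A\text{ is acyclic in $M$ for all }A\in\mathcal A\cup\{\emptyset,S\}.
\end{equation}
The vertices of the face $(w,\mathcal A)$ are the sign vectors $w_f\delta_f$ for $f\in\supp w$ and the sets $A\in\mathcal A$.
\end{definition}

Condition~\eqref{eq:face} is inherited by subsets of a face, and admissibility says that it holds for the empty face.

\subsection{The product structure}\label{sec:product}
Fix $e\in E$, and let $E':=E\setminus\{e\}$. By Lemma~\ref{lemma:C}(iii), $\Gr_2(M\setminus e)$ consists of the planes in $\Gr_2(M)$ which lie in $\R^{E'}$. Let $\Ocal$ be its complement in $\Gr_2(M)$.

A plane $P\not\subset\R^{E'}$ can be written uniquely as
\begin{equation}\label{eq:chart}
P=\ell+\R(\delta_e+x),\qquad\text{where }\ell=P\cap\R^{E'}\text{ is a line},\quad x\in\R^{E'},\quad x\perp\ell.
\end{equation}
The correspondence $P\leftrightarrow(\ell,x)$ is a homeomorphism. For each line $\ell\subset\R^{E'}$, define
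\[Z_\ell:=\{x\in\R^{E'}\mid x\perp\ell,\ \delta_e+x+\ell\subset C(M)\},\qquad\text{and let}\qquad D:=\{\ell\mid0\in Z_\ell\}.\]

\begin{lemma}\label{lemma:dilation}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The plane~\eqref{eq:chart} belongs to $\Ocal$ if and only if $x\in Z_\ell$.
\item If $x\in Z_\ell$, then $tx\in Z_\ell$ for all $t\geq0$. In particular, $\ell\in D$.
\item If $x\in Z_\ell$ is nonzero, then $\ell+\R x\in\Gr_2(M\setminus e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Lemma~\ref{lemma:C}(i) throughout. The scalar multiples of the points of the affine line $\delta_e+x+\ell$ are dense in $P$, which gives~(i). Multiplying the coordinates in $E'$ by $t>0$ takes this affine line to $\delta_e+tx+\ell$. This gives~(ii) for $t>0$, and the case $t=0$ follows because $C(M)$ is closed. Multiplying the coordinate $x_e$ by $0$ takes $P$ to $\ell+\R x$, which gives~(iii).
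\end{proof}

For a nonzero sign vector $Y$ on $E'$, let $\Pi_Y$ be the set of lines spanned by vectors of sign $Y$. These open simplices, with $\Pi_Y=\Pi_{-Y}$, partition the space of lines in $\R^{E'}$. Let $\Ocal_Y$ be the set of planes $P\in\Ocal$ with $P\cap\R^{E'}\in\Pi_Y$. Taking $\Lk_Y:=\Lk(M,Y,\delta_e)$, we now establish~\eqref{eq:intro_product}.

\begin{proposition}\label{prop:product}
Suppose that $\Pi_Y$ meets $D$. Then $(Y,\delta_e)$ is admissible, and there is a homeomorphism
\[\Ocal_Y\cong\Pi_Y\times\Cone(\Lk(M,Y,\delta_e))\]
over $\Pi_Y$, which takes the dilation $x\mapsto tx$ to the dilation of the cone. In particular, for each $\ell\in\Pi_Y$, the set of unit vectors in $Z_\ell$ is homeomorphic to $\Lk(M,Y,\delta_e)$.
\end{proposition}

\begin{proof}
Let $S:=\supp Y$ and $R:=E'\setminus S$. Given $\ell\in\Pi_Y$, let $y\in\ell$ be the unit vector of sign $Y$. For $A\subset S$, let $y_A$ be obtained from $y$ by setting the coordinates outside $A$ to zero. Every $x\in\R^{E'}$ has a unique expression
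\begin{equation}\label{eq:fan}
x\equiv\sum_{f\in\supp w}a_f\,w_f\delta_f+\sum_{A\in\mathcal A}b_A\,y_A\pmod\ell,
\end{equation}
where $w$ is a sign vector on $R$, $\mathcal A$ is a chain of nonempty proper subsets of $S$, and all $a_f$ and $b_A$ are positive. Indeed, $w$ and the $a_f$ are the signs and absolute values of the coordinates of $x$ in $R$. The chain $\mathcal A$ consists of the nonempty proper upper level sets of the function $f\mapsto x_f/y_f$ on $S$, and the $b_A$ are the gaps between consecutive values of this function.

Let $\Sigma$ be the simplicial complex of all pairs $(w,\mathcal A)$, without condition~\eqref{eq:face}. Then~\eqref{eq:fan} identifies the orthogonal complement of $\ell$ in $\R^{E'}$ with $\Cone(\Sigma)$, compatibly with dilations. This identification and its inverse are jointly continuous as $\ell$ varies in $\Pi_Y$.

For all but finitely many $s\in\R$, we have
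\[\sgn(\delta_e+x+sy)=\delta_e+w+Y^{A(s)},\qquad\text{where }A(s):=\{f\in S\mid x_f/y_f>-s\}.\]
The sets $A(s)$ that occur are exactly the members of $\mathcal A\cup\{\emptyset,S\}$. Since $C(M)$ is closed, the exceptional values of $s$ impose no further condition. Hence a vector $x\perp\ell$ lies in $Z_\ell$ if and only if $(w,\mathcal A)$ satisfies~\eqref{eq:face} with $u=\delta_e$. For $x=0$ and $\ell\in\Pi_Y\cap D$, this says that $(Y,\delta_e)$ is admissible. The remaining claims follow from Lemma~\ref{lemma:dilation}(i).
\end{proof}

\subsection{Link induction}

\begin{theorem}\label{thm:link}
Let $(Y,u)$ be an admissible pair. If $u$ is not a covector of $M$, then $\Lk(M,Y,u)$ is contractible.
\end{theorem}

\begin{proof}
Write $K:=\Lk(M,Y,u)$, and let $S$ and $R$ be as in Definition~\ref{dfn:link}. We argue by induction on $|R|$, for all oriented matroids at once.

Suppose that $R=\emptyset$. The sign vectors $T_\pm:=u\pm Y$ are acyclic and have support $E$. Hence they are topes, and $M$ has no loops. In the tope poset based at $T_-$, the interval $[T_-,T_+]$ consists of the topes of the form $u+Y^A$, ordered by inclusion of the sets $A$. Thus $K$ is the order complex of $(T_-,T_+)$.

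Assume that $[T_-,T_+]$ is the set of topes above a covector $X$. From $X\leq T_-$ and $X\leq T_+$ we get $X\leq u$. The tope $X\circ(-T_-)$ lies above $X$, so it belongs to the interval and agrees with $u$ on $\supp u$. This forces $X$ to be nonzero on all of $\supp u$. Therefore $X=u$, contrary to our hypothesis. So the interval is not facial, and $K$ is contractible by Theorem~\ref{thm:EW}.

Now suppose that $R\neq\emptyset$. Choose $f\in R$ and set $u_\pm:=u\pm\delta_f$. By Lemma~\ref{lemma:C}(iii), the faces of $K$ with $w_f=0$ form the complex
\[K_0:=\Lk(M\setminus f,Y,u).\]
The sign vector $\pm\delta_f$ is a vertex of $K$ exactly when $(Y,u_\pm)$ is admissible, and then its link in $K$ is
\[K_\pm:=\Lk(M,Y,u_\pm)\subset K_0.\]
No face contains both $\delta_f$ and $-\delta_f$. Hence $K$ is obtained from $K_0$ by attaching a cone over $K_\pm$ for each sign for which $(Y,u_\pm)$ is admissible. For each of $K_0$, $K_+$, and $K_-$, the set $R$ is replaced by $R\setminus\{f\}$. By~\eqref{eq:elim}, at most one of $u_+$ and $u_-$ is a covector of $M$, so there are two cases.

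\emph{Case 1: neither $u_+$ nor $u_-$ is a covector of $M$.} Then $u$ is not a covector of $M\setminus f$. By induction, $K_0$ is contractible, and so is each $K_\pm$ that is defined. Attaching a cone over a contractible subcomplex preserves the homotopy type, so $K$ is contractible.

\emph{Case 2: exactly one of them is a covector of $M$.} By symmetry, assume that it is $u_+$. If $w_f=0$ and $u+w+Y^A\leq X$ for a covector $X$, then
\[u_++w+Y^A\leq u_+\circ X,\]
and $u_+\circ X$ is a covector. It follows that $(Y,u_+)$ is admissible and that $K_+=K_0$. So attaching the first cone to $K_0$ produces a cone with apex $\delta_f$, which is contractible. If $(Y,u_-)$ is admissible, then $K_-$ is contractible by induction, and attaching the second cone preserves contractibility.
\end{proof}

\begin{example}
Let $M=\mu(V)$ for $V=\{x_1+x_2+x_3+x_4=0\}$, so that only $\pm(+,+,+,+)$ fail to be acyclic. Take $Y=(+,-,0,0)$ and $u=\delta_4$. Then $\Lk(M,Y,u)$ is the path with consecutive vertices $\{1\}$, $-\delta_3$, $\{2\}$, $\delta_3$. For $f=3$ we are in Case~2, with $u_-$ as the covector. Here $K_0=K_-$ consists of the two points $\{1\}$ and $\{2\}$, while $K_+$ is the point $\{2\}$.
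\end{example}

\subsection{Proof of Theorem~\ref{thm:OM_system}}

\begin{proposition}\label{prop:deletion}
If $e$ is not a coloop of $M$, then $\Gr_2(M\setminus e)$ is a deformation retract of $\Gr_2(M)$.
\end{proposition}

\begin{proof}
In the notation of Section~\ref{sec:product}, let
\[L:=\{(\ell,x)\mid x\in Z_\ell,\ \|x\|=1\}.\]
The sets $L$ and $D$ are compact and semialgebraic. By Lemma~\ref{lemma:dilation}, we have continuous maps
\[\phi:L\to D,\quad(\ell,x)\mapsto\ell,\qquad\qquad\psi:L\to\Gr_2(M\setminus e),\quad(\ell,x)\mapsto\ell+\R x.\]
Embed $D$ in $\Gr_2(M)$ by $\ell\mapsto\ell+\R\delta_e$, and consider the map
\[L\times[0,1]\to\Gr_2(M),\qquad(\ell,x,s)\mapsto\ell+\R\big((1-s)\delta_e+sx\big).\]
It equals $\phi$ at $s=0$ and $\psi$ at $s=1$. By~\eqref{eq:chart} and Lemma~\ref{lemma:dilation}, it sends $L\times(0,1)$ bijectively onto $\Ocal\setminus D$. We obtain a continuous bijection from the double mapping cylinder of $\phi$ and $\psi$ to $\Gr_2(M)$. By compactness, it is a homeomorphism.

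By Proposition~\ref{prop:product}, each fiber of $\phi$ is homeomorphic to a complex $\Lk(M,Y,\delta_e)$. Since $e$ is not a coloop, $\delta_e$ is not a covector, and this complex is contractible by Theorem~\ref{thm:link}. By Theorem~\ref{thm:Smale}, $\phi$ is a homotopy equivalence. Therefore the mapping cylinder of $\phi$ strongly deformation retracts onto $L\times\{1\}$. Gluing along $\psi$ gives the desired deformation retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OM_system}]
Property~\ref{C1} is Lemma~\ref{lemma:C}(ii). Property~\ref{C2} follows from Lemma~\ref{lemma:C}(iv) applied to a basis.

For~\ref{C3}, let $M\in\MacP(k,n)$ and $V\in\Gr_k(M)$. Choose a $k$-element set $B$ such that the coordinate projection $V\to\R^B$ is an isomorphism. For $t\in[0,1]$, let $d_t$ be the diagonal matrix that fixes the coordinates in $B$ and multiplies the others by $t$. Each $d_t$ is injective on $V$ and maps $C(M)$ into itself. In particular, $\R^B=d_0V\subset C(M)$, so $B$ is a basis of $M$.

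Delete the elements outside $B$ one at a time. The set $B$ remains a basis, so we never delete a coloop. By Proposition~\ref{prop:deletion}, the inclusion $\Gr_2(\R^B)\hookrightarrow\Gr_2(M)$ is a homotopy equivalence. The maps $P\mapsto d_tP$ give a homotopy between the inclusion $\Gr_2(V)\hookrightarrow\Gr_2(M)$ and the composite
\[\Gr_2(V)\xrightarrow{\ d_0\ }\Gr_2(\R^B)\hookrightarrow\Gr_2(M).\]
The first arrow is a homeomorphism, and~\ref{C3} follows.
\end{proof}

\section{From planes to characteristic classes}\label{sec:proof}

\subsection{Comparison with $\tilde\mu$}
Let $n<\infty$. Consider the space $\Ycal$ from~\eqref{eq:EY}, with its projections $p$ and $q$, for the system in Theorem~\ref{thm:OM_system}.

\begin{lemma}\label{lemma:compare}
The map $q:\Ycal\to\Gr(k,n)$ is a homotopy equivalence, and $p$ is homotopic to $\tilde\mu\circ q$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:C}(ii), a pair $(b,V)$ belongs to $\Ycal$ if and only if $\mu(V)\leq M$ for every vertex $M$ of the carrier of $b$. Thus $q^{-1}(V)$ is the order complex of $\{M\mid M\geq\mu(V)\}$, which is a cone. The first claim follows from Theorem~\ref{thm:Smale}.

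If $(b,V)\in\Ycal$, then by~\eqref{eq:carrier} the union of the carriers of $\tilde\mu(V)$ and $b$ is a chain. So the points $\tilde\mu(V)$ and $b$ lie in a common simplex, and the straight-line homotopy joins $\tilde\mu\circ q$ to $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KO}}
First let $n<\infty$. If $k$ is even, let $\kappa_n$ be the class given by Theorems~\ref{thm:system} and~\ref{thm:OM_system}. It satisfies $p^*\kappa_n=q^*[\gamma]$.

If $k$ is odd, adjoin a coloop to each $M\in\MacP(k,n)$. This embeds $\MacP(k,n)$ in $\MacP(k+1,n+1)$, and shows that the sets $\R\times C(M)$ form a system of cones of rank $k+1$ over $\MacP(k,n)$. Let $\kappa^+_n$ be its class, and let $\Ycal^+$ be the corresponding space~\eqref{eq:EY}. Pulling back the identity of Theorem~\ref{thm:system} along the map $\Ycal\to\Ycal^+$ given by $(b,V)\mapsto(b,\R\times V)$, we get $p^*\kappa_n^+=q^*[\gamma]+1$. In this case we set $\kappa_n:=\kappa_n^+-1$.

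In both cases, Lemma~\ref{lemma:compare} gives $q^*\tilde\mu^*\kappa_n=p^*\kappa_n=q^*[\gamma]$. Since $q$ is a homotopy equivalence, $\tilde\mu^*\kappa_n=[\gamma]$.

Now let $n=\infty$. Adjoining a loop to $M$ replaces $C(M)$ by $C(M)\times\{0\}$. By the last sentence of Theorem~\ref{thm:system}, the class $\kappa_{m+1}$ restricts to $\kappa_m$ for all finite $m\geq k$. For an increasing union $X=\bigcup_mX_m$ of finite complexes, we have the Milnor exact sequence
\[0\to{\varprojlim}^1KO^{-1}(X_m)\to KO(X)\to\varprojlim KO(X_m)\to0.\]
Hence there is a class $\kappa\in KO(\|\MacP(k,\infty)\|)$ which restricts to every $\kappa_m$. The difference $\tilde\mu^*\kappa-[\gamma]$ vanishes on every $\Gr(k,m)$, so it remains to check that ${\varprojlim}^1KO^{-1}(\Gr(k,m))=0$.

For a finite complex $Z$, the group $KO^{-1}(Z)$ is finitely generated, and $KO^{-1}(Z)\otimes\Q$ is naturally isomorphic to $\bigoplus_jH^{4j-1}(Z;\Q)$. The space $BO(k)$ has no rational cohomology in odd degrees. So if $m$ is fixed and $m'$ is large, then $H^i(\Gr(k,m');\Q)=0$ for all odd $i\leq\dim\Gr(k,m)$. It follows that the image of $KO^{-1}(\Gr(k,m'))$ in $KO^{-1}(\Gr(k,m))$ is finite. Thus the Mittag-Leffler condition holds, and the ${\varprojlim}^1$ term vanishes.

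Finally, for any $n\leq\infty$, represent $\kappa$ by a map to $\Z\times BO$, and let $\rho:\|\MacP(k,n)\|\to BO$ be its second component. Then $\rho\circ\tilde\mu$ is homotopic to the standard map $\Gr(k,n)\to BO$.\qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:bundles}}
We use the following stable splitting.

\begin{theorem}[\cite{MP89}; see also~\cite{Sch22}]\label{thm:MP}
For every $j$, the map of suspension spectra $\Sigma^\infty BO(j)_+\to\Sigma^\infty BO(j+1)_+$ has a left inverse up to homotopy.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Composing the left inverses in Theorem~\ref{thm:MP} gives maps $\Sigma^\infty BO(j)_+\to\Sigma^\infty BO(k)_+$ for $j\geq k$, each of which restricts to the preceding one up to homotopy. By the surjectivity in the Milnor sequence, they extend to a map $r:\Sigma^\infty BO_+\to\Sigma^\infty BO(k)_+$ which is left inverse to the standard inclusion. By Theorem~\ref{thm:KO}, the map $r\circ\Sigma^\infty\rho_+$ is then left inverse to $\Sigma^\infty\tilde\mu_+$. Applying $h^*$ gives a right inverse of $\tilde\mu^*$. The classes $\rho^*p_i\in H^{4i}(\|\MacP(k,\infty)\|;\Z)$ pull back under $\tilde\mu$ to the Pontryagin classes of $\gamma$.
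\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bundles}]
(i): Send the matroid bundle classified by $c:B\to\|\MacP(k,\infty)\|$ to the homotopy class of $\rho\circ c$. By Theorem~\ref{thm:KO}, the matroid bundle of $\xi$ is sent to the stable class of $\xi$. If $\dim B<k$, then $[B,BO(k)]\to[B,BO]$ is a bijection, so we obtain a left inverse.

(ii): The map $\rho\circ\tilde\mu:\Gr(k,n)\to BO$ induces an isomorphism on $\pi_i$ for $i<\min(k,n-k)$.
\end{proof}

\begin{remark}
The ring $H^*(BSO(k);\Z)$ is generated by the Euler class and classes pulled back from $BO(k)$~\cite{Bro82}. Since~\cite{AD02} provides the Euler class, all integral characteristic classes of oriented vector bundles also extend to matroid bundles equipped with an orientation.
\end{remark}

\section{The totally nonnegative case}\label{sec:TNN}
The spaces $\Gr_j(M)$ include the totally nonnegative Grassmannians studied in~\cite{GKL22}, as Example~\ref{ex:intro} suggests.

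\begin{example}
Let $M$ be the \emph{alternating} oriented matroid of rank $k$ on $\{1,\dots,n\}$. Its covectors are the sign vectors of $(f(1),\dots,f(n))$, where $f$ is a real polynomial of degree less than $k$. Hence $C(M)$ is the set of vectors with at most $k-1$ sign changes, ignoring zeros. A theorem of Gantmacher and Krein (see~\cite[Theorem~1.1]{Kar17}) states that a $k$-plane lies in this set if and only if it is totally nonnegative. Thus $\Gr_k(M)=\Gr_{\geq0}(k,n)$. By Theorem~\ref{thm:OM_system}, the space of $2$-planes all of whose vectors have at most $k-1$ sign changes is homotopy equivalent to $\Gr(2,k)$.
\end{example}

For general $M$, the space $\Gr_2(M)$ is assembled from copies of positroid cells.

\begin{proposition}\label{prop:CW}
Let $M$ be an oriented matroid on $\{1,\dots,n\}$. The sets $\mu^{-1}(N)$, for $N\in\MacP(2,n)$ with $C(N)\subset C(M)$, form a regular CW decomposition of $\Gr_2(M)$.
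\end{proposition}
\begin{proof}
These sets partition the closed subset $\Gr_2(M)$ of $\Gr(2,n)$. Every rank $2$ oriented matroid $N$ is realized by a $2\times n$ matrix. Negate some columns so that all nonzero columns have arguments in $[0,\pi)$, and then sort them by argument. All $2\times2$ minors become nonnegative. So a signed permutation of the coordinates takes $\mu^{-1}(N)$ to a positroid cell of $\Gr_{\geq0}(2,n)$. By~\cite[Corollary~1.2]{GKL22}, the closure of this cell is a union of positroid cells, and is a closed ball with the given cell as its interior. Positroid cells are fibers of $\mu$, and signed permutations permute the fibers of $\mu$. The result follows.
\end{proof}

In particular, the space $\Ecal$ used to define $\kappa$ is a finite regular CW complex. Its cells are indexed by the pairs consisting of a chain $M_0<\dots<M_m$ and a rank $2$ oriented matroid $N$ with $C(N)\subset C(M_0)$.

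\section{Further directions}\label{sec:further}
Our construction produces a virtual bundle of rank $k$. It would be interesting to know whether an actual bundle can be found.

\begin{problem}
Does $\tilde\mu:BO(k)\to\|\MacP(k,\infty)\|$ have a left homotopy inverse as a map of spaces?
\end{problem}

A matroid bundle now has two stable spherical fibrations: the one constructed in~\cite{AD02}, and the one underlying $\kappa$. They agree when the matroid bundle comes from a vector bundle.

\begin{problem}
Do these two fibrations agree for all matroid bundles? Can $\kappa$ be used to put a smooth structure on a combinatorial differential manifold?
\end{problem}

Finally, we have defined the Pontryagin classes of a matroid bundle only as cohomology classes, whereas the formula of~\cite{GM92} produces explicit cycles.

\begin{problem}
Use the cell structure of Proposition~\ref{prop:CW} to write down integral cocycles on $\|\MacP(k,n)\|$ representing the classes $\rho^*p_i$.
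\end{problem}

\begin{thebibliography}{BLSWZ}

\bibitem[And98]{And98} L.~Anderson, \emph{Homotopy groups of the combinatorial Grassmannian}, Discrete Comput. Geom. \textbf{20} (1998), 549--560.

\bibitem[And99]{And99} L.~Anderson, \emph{Matroid bundles}, in Math. Sci. Res. Inst. Publ. \textbf{38}, Cambridge Univ. Press, 1999, 1--21.

\bibitem[And01]{And01} L.~Anderson, \emph{Representing weak maps of oriented matroids}, European J. Combin. \textbf{22} (2001), 579--586.

\bibitem[AD02]{AD02} L.~Anderson and J.~F. Davis, \emph{Mod 2 cohomology of combinatorial Grassmannians}, Selecta Math. (N.S.) \textbf{8} (2002), 161--200; arXiv:math/9911158.

\bibitem[Ati68]{Ati68} M.~F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford (2) \textbf{19} (1968), 113--140.

\bibitem[Bab93]{Bab93} E.~K. Babson, \emph{A combinatorial flag space}, Ph.D. thesis, MIT, 1993.

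\bibitem[Bec74]{Bec74} J.~C. Becker, \emph{Characteristic classes and $K$-theory}, in Lecture Notes in Math. \textbf{428}, Springer, 1974, 132--143.

\bibitem[BG75]{BG75} J.~C. Becker and D.~H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem[BG76]{BG76} J.~C. Becker and D.~H. Gottlieb, \emph{Transfer maps for fibrations and duality}, Compositio Math. \textbf{33} (1976), 107--133.

\bibitem[Bis03]{Bis03} D.~K. Biss, \emph{The homotopy type of the matroid Grassmannian}, Ann. of Math. (2) \textbf{158} (2003), 929--952; erratum, \textbf{170} (2009), 493.

\bibitem[BLSWZ]{BLSWZ} A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White, and G.~M. Ziegler, \emph{Oriented matroids}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[Bro82]{Bro82} E.~H. Brown, Jr., \emph{The cohomology of $BSO_n$ and $BO_n$ with integer coefficients}, Proc. Amer. Math. Soc. \textbf{85} (1982), 283--288.

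\bibitem[Ede84]{Ede84} P.~H. Edelman, \emph{The acyclic sets of an oriented matroid}, J. Combin. Theory Ser. B \textbf{36} (1984), 26--31.

\bibitem[EW85]{EW85} P.~H. Edelman and J.~W. Walker, \emph{The homotopy type of hyperplane posets}, Proc. Amer. Math. Soc. \textbf{94} (1985), 221--225.

\bibitem[FS00]{FS00} S.~Fomin and M.~Shapiro, \emph{Stratified spaces formed by totally positive varieties}, Michigan Math. J. \textbf{48} (2000), 253--270.

\bibitem[GKL22]{GKL22} P.~Galashin, S.~N. Karp, and T.~Lam, \emph{Regularity theorem for totally nonnegative flag varieties}, J. Amer. Math. Soc. \textbf{35} (2022), 513--579.

\bibitem[GM92]{GM92} I.~M. Gelfand and R.~D. MacPherson, \emph{A combinatorial formula for the Pontrjagin classes}, Bull. Amer. Math. Soc. (N.S.) \textbf{26} (1992), 304--309.

\bibitem[Kar17]{Kar17} S.~N. Karp, \emph{Sign variation, the Grassmannian, and total positivity}, J. Combin. Theory Ser. A \textbf{145} (2017), 308--339.

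\bibitem[Mac93]{Mac93} R.~MacPherson, \emph{Combinatorial differential manifolds}, in Topological methods in modern mathematics, Publish or Perish, 1993, 203--221.

\bibitem[MS06]{MS06} J.~P. May and J.~Sigurdsson, \emph{Parametrized homotopy theory}, Math. Surveys Monogr. \textbf{132}, Amer. Math. Soc., 2006.

\bibitem[Mil64]{Mil64} J.~Milnor, \emph{Microbundles. I}, Topology \textbf{3} (1964), suppl.~1, 53--80.

\bibitem[MP89]{MP89} S.~A. Mitchell and S.~B. Priddy, \emph{A double coset formula for Levi subgroups and splitting $BGL_n$}, in Lecture Notes in Math. \textbf{1370}, Springer, 1989, 325--334.

\bibitem[Mn\"e07]{Mne07} N.~Mn\"ev, \emph{On D.~K. Biss' papers ``The homotopy type of the matroid Grassmannian'' and ``Oriented matroids, complex manifolds, and a combinatorial model for BU''}, arXiv:0709.1291.

\bibitem[Qui73]{Qui73} D.~Quillen, \emph{Higher algebraic $K$-theory. I}, in Lecture Notes in Math. \textbf{341}, Springer, 1973, 85--147.

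\bibitem[Sch22]{Sch22} S.~Schwede, \emph{Splittings of global Mackey functors and regularity of equivariant Euler classes}, Proc. Lond. Math. Soc. (3) \textbf{125} (2022), 258--276.

\bibitem[Seg68]{Seg68} G.~Segal, \emph{The representation ring of a compact Lie group}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{34} (1968), 113--128.

\bibitem[Seg73]{Seg73} G.~Segal, \emph{The stable homotopy of complex projective space}, Quart. J. Math. Oxford (2) \textbf{24} (1973), 1--5.

\bibitem[Sma57]{Sma57} S.~Smale, \emph{A Vietoris mapping theorem for homotopy}, Proc. Amer. Math. Soc. \textbf{8} (1957), 604--610.

\end{thebibliography}

\end{document}
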